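\documentclass[oneside,english]{amsart}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\def\p{\partial}
\def\e{\varepsilon}
\def\C{\mathbb{C}}
\def\cO{\mathcal{O}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cG{\mathcal{G}}
\def\cR{\mathcal{R}}
\def\cW{\mathcal{W}}
\def\sB{\mathsf{B}}
\def\sC{\mathsf{C}}
\def\sD{\mathsf{D}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Rational Dilation and the Ising Boundary Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the compact subsets of the plane on which rational dilation holds. In particular, it fails on every domain with two or more holes, and on some sets it fails even up to similarity. The main tool is the boundary condition of the Ising model, which lets us deform the Ahlfors map in two non-commuting directions, with bounds independent of the number of boundary components.
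\end{abstract}

\maketitle

\section{Introduction}

Von Neumann's notion of a spectral set ties operator theory to function theory in the plane. A compact set $X\subset\C$ is a spectral set for a Hilbert space operator $T$ if $\sigma(T)\subset X$ and $\|f(T)\|\le\sup_X|f|$ for all rational $f$ with poles off $X$. This happens whenever $T$ has a \emph{normal boundary dilation}, that is, a normal operator $T'$ on a larger space, with spectrum in $\p X$, such that each $f(T)$ is the compression of $f(T')$. One says that \emph{rational dilation holds on $X$} if the converse is true (see \cite{Ar,P02} and references therein).

\smallskip
Our aim is to decide, for every compact $X$, whether rational dilation holds.

\smallskip
The case of low connectivity is classical. The answer is positive for the disk (Sz.-Nagy), for sets with connected complement (Berger, Foia\c{s}, Lebow), and for the annulus (Agler \cite{A85}). Agler, Harland and Raphael \cite{AHR} found by machine computation a counterexample on a domain with two holes. Dritschel and McCullough \cite{DM} proved that rational dilation fails on all smooth domains with exactly two holes. Pickering \cite{Pi} treated more holes when the Schottky double is hyperelliptic, which is a symmetry condition. To our knowledge, the question has remained open for general domains with three or more holes. On the positive side, Douglas and Paulsen \cite{DP} showed that on smooth finitely connected domains a dilation always exists after a similarity.

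\smallskip
On a multiply-connected domain $D$, periods prevent us from prescribing the real part of a holomorphic function on $\p D$. Hongler and Phong \cite{HP} observed that this obstruction disappears for the boundary condition of the Ising model,
\begin{equation}\label{ising}
\Phi\ \text{holomorphic on }D,\qquad \Im\big((\Phi-\rho)\nu^{1/2}\big)=0\ \text{ on }\p D,
\end{equation}
where $\nu$ is the outer normal. The reason is that $\oint\Phi^2dz$ vanishes for holomorphic $\Phi$, while the homogeneous boundary condition gives its integrand a fixed direction. We use \eqref{ising} to show that the infinitesimal deformations of the Ahlfors map are unobstructed to second order, even when they have matrix coefficients. Two holes provide two such deformations. Coupling them to anticommuting matrices, we obtain a matrix function which loses half as much derivative as it would if it were built out of scalar functions. This contradicts rational dilation. The estimates do not depend on the number of boundary curves, so they pass to arbitrary compact sets.

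\smallskip
Several ingredients are borrowed. Lemma \ref{lem:real} is Agler's separation argument \cite{A90}, which also underlies \cite{DM,Pi}. The use of non-commuting matrices in nearly nilpotent representations goes back to Parrott \cite{Par} and Paulsen \cite{P92}. Section \ref{sec:suff} combines Agler's annulus theorem with methods of Vitushkin, Mlak, Davie, Gamelin--Garnett and Cole--Gamelin \cite{Ga,Ml,Da,GG,CG}.

\section{Statement of the main results}

Let $X\subset\C$ be compact and non-empty, with interior $X^\circ$. We write $\cO(X)$ for the functions holomorphic near $X$, $\|\cdot\|_X$ for the supremum norm, and $R(X)$ for the closure of $\cO(X)$ in $C(X)$. By Runge's theorem, rational functions may be replaced throughout by $\cO(X)$. The analytic capacity $\gamma(U)$ of a set $U$ is the supremum of $|g'(\infty)|$ over the functions $g$ which are holomorphic off a compact subset of $U$, bounded by $1$, and zero at $\infty$. Open disks are denoted by $B(z,r)$.

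\begin{thm}\label{main}
Rational dilation holds on $X$ if and only if both of the following conditions are satisfied.

{\rm(i)} Every component of $X^\circ$ is simply or doubly connected.

{\rm(ii)} There is $c>0$ such that $\gamma(B(z,r)\setminus X)\ge cr$ whenever $z\notin X^\circ$ and $r$ is less than the diameter of the component of $\C\setminus X^\circ$ containing $z$.
\end{thm}

If $\C\setminus X$ has finitely many components, then (ii) is automatic, because the capacity of an arc is at least a quarter of its diameter. Thus \emph{rational dilation holds on a smooth finitely connected domain exactly when it has at most one hole}.

\smallskip
By Arveson's theorem \cite{Ar}, $T$ has a normal boundary dilation if and only if $\|F(T)\|\le\|F\|_X$ for all matrix functions $F$ with entries in $\cO(X)$. Set
\[
K_N(X):=\sup\|F(T)\|,
\]
where $T$ runs over the \emph{finite matrices} having $X$ as a spectral set, and $F$ runs over the $N\times N$ functions with $\|F\|_X\le1$. Rational dilation forces $K_N(X)=1$ for all $N$. The heart of the paper is the following theorem.

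\begin{thm}\label{holes}
If some component of $X^\circ$ is neither simply nor doubly connected, then $K_2(X)>1$.
\end{thm}

Say that $X$ has \emph{thin clusters} if for all $d\ge1$ and $\eta\in(0,1)$ there are $r,s>0$ and $x_0,\dots,x_d\in\C\setminus X^\circ$ with
\begin{equation}\label{cluster}
20s\le|x_i-x_j|\le\eta r\quad(i\ne j),\qquad \gamma(B(x_0,2r)\setminus X)\le\eta s .
\end{equation}
An example is the closed unit disk with the disks $B(1/k,4^{-k})$, $k\ge2$, removed: take $x_j=1/(n+j)$, $r=1/(4n)$ and $s=1/(100n^2)$, with $n$ large. For such sets the conclusion of Douglas and Paulsen fails too.

\begin{thm}\label{thin}
If $X$ has thin clusters, then $\sup_NK_N(X)=\infty$. Consequently, $X$ is a spectral set for an operator which is not similar to any operator with a normal boundary dilation.
\end{thm}

These two theorems give the necessity in Theorem \ref{main}. For (i) this is clear. If (ii) fails, choose $x_0\notin X^\circ$ and $r$ such that $2r$ is less than the diameter of the component of $x_0$ and $\gamma(B(x_0,2r)\setminus X)\le\eta^2r/(40d)$. Put $s=\eta r/(40d)$, and pick $x_j$ in that component with $|x_j-x_0|=20js$. Then \eqref{cluster} holds. Sufficiency is proved in Section \ref{sec:suff}.

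\section{Proof of Theorem \ref{holes}}

Given $a\in X$, let $\cB$ be the set of $\psi\in\cO(X)$ with $\psi(a)=0$ and $\|\psi\|_X<1$. An $N\times N$ \emph{transfer function} is a function
\[
G=\sB(I-Z\sD)^{-1}Z\sC,\qquad Z={\rm diag}(\psi_1,\dots,\psi_M),\quad\psi_j\in\cB,
\]
where $\left(\begin{smallmatrix}0&\sB\\ \sC&\sD\end{smallmatrix}\right)$ is a constant unitary matrix of size $N+M$. Unitarity gives
\begin{equation}\label{unit}
\sB\sB^*=\sC^*\sC=I_N,\qquad \sD\sB^*=0,\qquad\sC^*\sD=0 .
\end{equation}
It also gives $I-GG^*=H(I-ZZ^*)H^*$ with $H=\sB(I-Z\sD)^{-1}$, so that $\|G\|_X\le1$. If $b_j$ and $c_j$ are the rows of $\sB^*$ and $\sC$, then $\sum|b_j|^2=\sum|c_j|^2=N$ and
\begin{equation}\label{expand}
G=\sum_j\psi_j\,b_j^*c_j+\cR,\qquad \cR=\sB Z\sD(I-Z\sD)^{-1}Z\sC .
\end{equation}

Let $\tau$ be the normalized trace. Let $\sigma_1,\sigma_2$ be two anticommuting Pauli matrices, so that $(t_1\sigma_1+t_2\sigma_2)^2=|t|^2I$ for $t\in\mathbb{R}^2$. Theorem \ref{holes} follows from three lemmas.

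\begin{lem}[Realization]\label{lem:real}
Let $S\subset X$ be a finite set containing $a$. Let $F$ be an $N\times N$ function with entries in $\cO(X)$, such that $F(a)=0$ and $K_N(X)\|F\|_X<1$. Then $F$ agrees on $S$ with a transfer function.
\end{lem}

\begin{lem}[Key Lemma]\label{lem:key}
Let $\Omega$ be a component of $X^\circ$ which is neither simply nor doubly connected. Then there are a point $a\in\Omega$, a compact set $L\subset\Omega$, a constant $C$, a holomorphic function $f$ on $\Omega$ with $|f|<1$, $f(a)=0$, $f'(a)>0$, and linear functionals $m=(m_1,m_2)$ on $H^\infty(\Omega)$ with $|m(\psi)|\le C\max_L|\psi|$, for which the following holds. Set $\ell(\psi)=\psi'(a)/f'(a)$ and, for $2\times2$ functions,
\[
\Delta(F)=1-\Re\tau(\ell(F)),\qquad J(F)=\Im\sum_{k=1}^2\tau(\sigma_km_k(F)).
\]

{\rm(a)} If $\psi\in\cB$ and $\psi'(a)\ge0$, then $\delta=1-\ell(\psi)$ lies in $[0,1]$, and
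\[
\max_L|\psi-f|+|m(\psi)|\le C\sqrt\delta,\qquad|\Im m(\psi)|\le\sqrt{2\delta}+C\delta .
\]

{\rm(b)} For every small $\e>0$ there is a $2\times2$ function $F$ with entries in $\cO(X)$, such that $F(a)=0$, $\|F\|_X<1$, and
\[
\Delta(F)\le\e^2+C\e^3,\qquad J(F)\ge2\e-C\e^2 .
\]
\end{lem}

\begin{lem}[Transfer functions]\label{lem:transfer}
In the setting of Lemma \ref{lem:key}, there is $C$ such that every $2\times2$ transfer function $G$ satisfies $\Delta(G)\ge0$ and
\begin{equation}\label{ineq}
J(G)\le\sqrt{2\Delta(G)}+C\Delta(G).
\end{equation}
\end{lem}

\begin{proof}[Proof of Theorem \ref{holes}]
Suppose that $K_2(X)=1$, and take $F$ as in Lemma \ref{lem:key}(b). Apply Lemma \ref{lem:real} to finite sets increasing to a countable dense subset of $\Omega$. By Vitali's theorem, the resulting transfer functions converge to $F$ locally uniformly on $\Omega$. So $F$ satisfies \eqref{ineq}, and $2\e\le\sqrt2\,\e+C\e^2$. This is false for small $\e$.
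\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:real}]
In the real vector space of Hermitian $N\times N$ kernels on $S\times S$, consider the convex cone generated by
\[
\big(1-\psi(z)\overline{\psi(w)}\big)h(z)h(w)^*,\qquad\psi\in\cB,\quad h:S\to\C^N .
\]
Suppose that $I-F(z)F(w)^*$ is not in this cone. Then some non-zero linear functional $\lambda$ is non-negative on the cone and satisfies $\lambda(I-F(z)F(w)^*)\le0$.

Complexify $\lambda$ and put $\langle h,k\rangle=\lambda(h(z)k(w)^*)$. This form is positive semi-definite, since $0\in\cB$, and multiplication by any $\psi\in\cB$ is contractive for it. Together with $1$, these $\psi$ span all functions on $S$. Hence multiplication by $z$ induces an operator $T$ on the quotient by the null vectors, with $\sigma(T)\subset S$ and $\|\psi(T)\|\le1$ for $\psi\in\cB$. Every element of $\cO(X)$ of norm less than $1$ is the composition of an automorphism of the disk with an element of $\cB$. So $X$ is a spectral set for $T$, by von Neumann's inequality.

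Let $e_1,\dots,e_N$ be the constant coordinate vectors. They generate all $h$ under multiplications, and $\lambda\ne0$, so $\lambda(I)=\sum\|e_i\|^2>0$. With $F^t$ the transpose,
\[
\lambda(F(z)F(w)^*)=\sum_j\Big\|\sum_iF_{ij}(T)e_i\Big\|^2\le\|F^t(T)\|^2\lambda(I)<\lambda(I).
\]
This is a contradiction.

Thus $I-F(z)F(w)^*=H(z)(I-Z(z)Z(w)^*)H(w)^*$ on $S$, with $Z$ as above and some $N\times M$ function $H$. In other words, the block rows $[I,\ HZ]$ and $[F,\ H]$ have the same Gram kernel. Hence there is a unitary matrix with
\[
[I,\ H(z)Z(z)]\begin{pmatrix}\mathsf A&\sB\\ \sC&\sD\end{pmatrix}=[F(z),\ H(z)],\qquad z\in S.
\]
At $z=a$ we get $\mathsf A=0$. Eliminating $H$ gives the result.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:transfer}]
Unimodular factors in the $\psi_j$ can be absorbed in the rows of $\sC$ and $\sD$, so we may assume that $\psi_j'(a)\ge0$. Put $\delta_j=1-\ell(\psi_j)$. The term $\cR$ in \eqref{expand} vanishes to second order at $a$. Therefore, with $\Delta=\Delta(G)$,
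\[
4\Delta=\sum_j\delta_j\big(|b_j|^2+|c_j|^2\big)+\sum_j(1-\delta_j)|b_j-c_j|^2 .
\]
In terms of the weights $\theta_j=\frac14(|b_j|^2+|c_j|^2)$, whose sum is $1$, we obtain
\begin{equation}\label{weights}
\sum\theta_j\delta_j\le\Delta,\qquad\sum|b_j-c_j|^2\le8\Delta .
\end{equation}

We first estimate $\cR$. By \eqref{unit} and the identity $\sD(I-Z\sD)^{-1}=(I-\sD Z)^{-1}\sD$,
\[
\cR=(\sB Z-f\sC^*)\,\sD(I-Z\sD)^{-1}\,(Z\sC-f\sB^*).
\]
By the Schwarz--Pick lemma, $\|Z\|$ is bounded on $L$ by a constant less than $1$. By Lemma \ref{lem:key}(a) and \eqref{weights}, the two outer factors have Hilbert--Schmidt norm at most $C\sqrt\Delta$ on $L$. For instance, $Z\sC-f\sB^*=(Z-f)\sC+f(\sC-\sB^*)$. Hence $|J(\cR)|\le C\Delta$.

The sum in \eqref{expand} contributes $\frac12\Im\sum_{j,k}m_k(\psi_j)\,c_j\sigma_kb_j^*$ to $J(G)$. Replace both $b_j$ and $c_j$ by $y_j=\frac12(b_j+c_j)$. The error is at most
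\[
C\sum_j\sqrt{\delta_j\theta_j}\,|b_j-c_j|\le C\Delta .
\]
The vector $(y_j\sigma_1y_j^*,\,y_j\sigma_2y_j^*)$ is real, of length at most $|y_j|^2\le2\theta_j$. Thus
\[
J(G)\le\sum_j\theta_j|\Im m(\psi_j)|+C\Delta\le\sum_j\theta_j\sqrt{2\delta_j}+C\Delta\le\sqrt{2\Delta}+C\Delta .\qedhere
\]
\end{proof}

\section{Proof of Lemma \ref{lem:key}}

\subsection{Function theory on smooth domains}

Let $D$ be a bounded domain whose boundary consists of finitely many disjoint analytic Jordan curves, so that $dz=i\nu\,ds$ on $\p D$. By \cite[Theorem 1]{HP}, the problem \eqref{ising} has a unique solution in the Hardy space $H^2(D)$ for each $\rho\in L^2(\p D)$. Solving it for $\rho$ and for $i\rho$, we can write
\begin{equation}\label{split}
\rho=\Phi_1+\overline{\nu\Phi_2},\qquad\Phi_1,\Phi_2\in H^2(D).
\end{equation}
The two terms are orthogonal, because $\oint\Phi_1\Phi_2\,dz=0$. This is the decomposition associated with the Szeg\H{o} projection \cite{Be}. If $\rho$ is real-analytic, then $\Phi_1$ and $\Phi_2$ extend holomorphically across $\p D$, by reflection.

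Fix $a\in D$, and apply \eqref{split} to $\overline{\nu/(z-a)}$. We get functions $u$ and $v$, with $v$ and $u-(z-a)^{-1}$ holomorphic near $\overline D$, such that $\overline v=\nu u$ on $\p D$. They are $2\pi$ times the Garabedian and Szeg\H{o} kernels. We use the classical theorem of Ahlfors and Garabedian (see \cite[Chapter 13]{Be}, or \cite[\S2]{YR}): \emph{$u$ has no zeros on $\overline D$, and the Ahlfors map $f=v/u$ satisfies $|f|<1$ in $D$ and maps each boundary curve homeomorphically onto the unit circle, preserving orientation.}

Let $\cA$ be the space of functions holomorphic near $\overline D$ and vanishing at $a$. Set
\[
\alpha=f'(a)=v(a)=\frac1{2\pi}\int_{\p D}|v|^2ds,\qquad d\mu=\frac{|u|^2ds}{2\pi\alpha}.
\]
Then $\bar f\,d\mu=u^2dz/(2\pi i\alpha)$, and the residue theorem gives
\begin{equation}\label{res}
\int\psi\bar f\,d\mu=\frac{\psi'(a)}\alpha,\qquad\int\psi q\bar f\,d\mu=0\qquad(\psi,q\in\cA).
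\end{equation}
Taking $\psi=fg$, we see that $\int g\,d\mu=g(a)$ for $g$ holomorphic near $\overline D$. In particular $\mu$ is a probability measure. Cauchy's formula for $(\psi u)^2$ gives
\begin{equation}\label{point}
|\psi(z)u(z)|^2\le\frac{\alpha}{\dist(z,\p D)}\,\|\psi\|_{L^2(\mu)}^2\qquad(\psi\in\cA,\ z\in D).
\end{equation}

\subsection{Approximation of $X$}

The complement of $\Omega$ in the sphere has at least three components. From a smooth exhaustion of $\Omega$ we obtain smooth Jordan curves $\Gamma_1,\Gamma_2\subset\Omega$ whose insides $E_1,E_2$ have disjoint closures and are not contained in $\Omega$. Each $E_j$ meets $\p\Omega\subset\p X$, so it contains a point $w_j\notin X$. Put $\Gamma=\Gamma_1\cup\Gamma_2$ and $E_0=\C\setminus(\overline{E_1}\cup\overline{E_2})$. Fix $a\in\Omega\cap E_0$, and let $L$ be the union of $\Gamma$ and a small circle about $a$.

Choose open sets $O_n\supset X$ with analytic boundary, within distance $1/n$ of $X$. Let $D_n$ be the component of $O_n$ containing $\Omega$. A holomorphic function on $D_n$, extended by $0$ to the rest of $O_n$, belongs to $\cO(X)$. We apply \S4.1 to $D=D_n$ with $n$ large, and often omit the index $n$. \emph{No constant below depends on $n$.}

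By \eqref{res} with $\psi=z-a$, and by the Schwarz lemma,
\[
1/\diam D_n\le\alpha_n\le1/\dist(a,\p\Omega).
\]
By \eqref{point}, the functions $(z-a)u_n$ are locally uniformly bounded in $\Omega$. They have no zeros and equal $1$ at $a$. After passing to a subsequence, $f_n$ and $(z-a)u_n$ converge locally uniformly on $\Omega$, and the second limit has no zeros by Hurwitz's theorem. The limit of the $f_n$ is the function $f$ of Lemma \ref{lem:key}. From \eqref{point} and the Schwarz--Pick lemma we get
\begin{equation}\label{interior}
\max_L|\psi|\le C\|\psi\|_{L^2(\mu_n)}\quad(\psi\in\cA),\qquad\max_L|f_n|\le1-C^{-1}.
\end{equation}

We also have
\begin{equation}\label{mass}
\liminf_n\mu_n(E_j)>0,\qquad j=0,1,2 .
\end{equation}
Indeed, let $Q$ be rational with poles in $\{w_1,w_2,\infty\}$. By Cauchy's theorem on $D_n\cap E_j$, the integral of $(z-a)^2u_n^2Q\,dz$ over $\p E_j$ has modulus at most $C_Q\,\mu_n(E_j)$. These $Q$ are dense in $C(\Gamma)$, by the theorems of Runge and Hartogs--Rosenthal. If \eqref{mass} failed, the limit of $(z-a)u_n$ would therefore vanish on $\p E_j$.

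\subsection{A maximum principle for the Ising condition}

Call $\chi$ a \emph{step function} if it is equal to a real constant on each of $E_0,E_1,E_2$. The next lemma turns the $L^2$ estimate in \eqref{split} into a uniform one.

\begin{lem}[Bounded splitting]\label{lem:bounded}
For every step function $\chi$ and every $\varphi\in\cA$, there are $p,q\in\cA$, depending real-linearly on $\chi$, such that
\[
\chi\varphi=p+f\bar q\ \text{ on }\p D,\qquad\|p\|_\infty+\|q\|_\infty\le C\|\chi\|_\infty\|\varphi\|_\infty .
\]
\end{lem}

\begin{proof}
We may assume that $\|\chi\|_\infty=\|\varphi\|_\infty=1$. Apply \eqref{split} to $\rho=\chi\varphi u$, and set $p=\Phi_1/u$, $q=\Phi_2/u$. Since $\overline{\nu u}/u=f$, we obtain the stated identity. By orthogonality, $p$ and $q$ have norm at most $1$ in $L^2(\mu)$. So they are bounded by $C$ on $\Gamma$, by \eqref{interior}.

Fix $j$, and let $P=\chi|_{E_j}\,\varphi-p$. On $\p D\cap E_j$ we have $P=f\bar q$ and $q=f\bar P$. Hence both $\phi=P+q$ and $\phi=i(P-q)$ satisfy
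\begin{equation}\label{hom}
\phi=f\bar\phi\quad\text{on }\p D\cap E_j .
\end{equation}
This is the homogeneous condition \eqref{ising} for $\phi u$. It suffices to show that
\begin{equation}\label{max}
|\phi|\le2M\ \text{ on }D\cap E_j,\qquad\text{where }M=\max_{\p E_j}\frac{|\phi|}{1-|f|}\le C .
\end{equation}

Let $\xi\in\C$ with $|\xi|>M$, and consider $\Psi=\xi+\bar\xi f-\phi$. On $\p E_j$ we have $|\Psi-\xi|<|\xi|$, so the argument of $\Psi$ has no net change along $\p E_j$. Let $k$ be the number of curves of $\p D$ lying in $E_j$. The function $\Psi$ satisfies \eqref{hom}, so along each of these curves it is a real multiple of $f^{1/2}$. As $f$ winds once along each curve, the argument principle, with small indentations at the boundary zeros, gives
\[
2\,\#\{\text{zeros in }D\cap E_j\}+\#\{\text{zeros on }\p D\cap E_j\}=k,
\]
where zeros are counted with multiplicity. But $f^{1/2}$ changes sign after one turn around a boundary curve. So $\Psi$ vanishes somewhere on each of the $k$ curves. It follows that $\Psi$ has no zero in $D\cap E_j$.

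Now let $z\in D\cap E_j$. Since $|f(z)|<1$, we can write $\phi(z)=\xi+\bar\xi f(z)$ for some $\xi$. By what we have just proved, $|\xi|\le M$. This gives \eqref{max}.
\end{proof}

\subsection{Deformations of the Ahlfors map}

Let $\chi$ be a step function. Lemma \ref{lem:bounded} with $\varphi=f$ gives $\chi=\bar fp+\bar q$. Define a real function $h$ on $\p D$ by
\begin{equation}\label{h}
\chi=h+2\Re q .
\end{equation}
Then $fh=p-fq$ belongs to $\cA$. Thus $f(1+i\e h)$ is holomorphic, and has modulus $1$ on $\p D$ up to first order in $\e$.

To correct it at second order, apply Lemma \ref{lem:bounded} again, with $\varphi=fh$. We get $\chi h=\bar fp'+\bar q'$ with $p',q'\in\cA$. Since $h^2=\chi h-2\Re(hq)$, it follows that
\begin{equation}\label{W}
h^2=\Re(\bar fW)\ \text{ on }\p D,\qquad W:=p'+fq'-2(fh)q\in\cA .
\end{equation}
Moreover $\|q\|_\infty+\|h\|_\infty\le C\|\chi\|_\infty$ and $\|W\|_\infty\le C\|\chi\|_\infty^2$. If $\int\chi\,d\mu=0$, then $\int h\,d\mu=0$.

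\begin{lem}[Non-degeneracy]\label{lem:nondeg}
For large $n$, every step function with $\int\chi\,d\mu_n=0$ satisfies $\|\chi\|_\infty\le C\|h\|_{L^2(\mu_n)}$.
\end{lem}

\begin{proof}
Otherwise, along a subsequence, there are step functions $\chi_n$ of norm $1$, with convergent values, such that $\|\chi_n-2\Re q_n\|_{L^2(\mu_n)}\to0$. The $q_n$ are uniformly bounded, so we may assume that the image measures $(q_n)_*\mu_n$ converge weakly. Their limit $\lambda$ is supported on a union $Y$ of at most three vertical segments.

For every polynomial $P$ we have $\int P(q_n)\,d\mu_n=P(0)$, and hence $\int P\,d\lambda=P(0)$. By Lavrentiev's theorem, the polynomials are dense in $C(Y\cup\{0\})$. So $\lambda$ is the point mass at $0$. Then $\|q_n\|_{L^2(\mu_n)}\to0$, and therefore $\|\chi_n\|_{L^2(\mu_n)}\to0$. This contradicts \eqref{mass}.
\end{proof}

\subsection{End of proof of Lemma \ref{lem:key}}

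The step functions of mean zero form a two-dimensional space. This is where we use the two holes. By Lemma \ref{lem:nondeg}, we can choose uniformly bounded step functions $\chi_1,\chi_2$ of mean zero such that the corresponding $h_1,h_2$ are orthonormal in $L^2(\mu_n)$. Let $q_k$ and $W_k$ be as in \eqref{h} and \eqref{W}. For $\psi\in\cA$, set
\[
\ell^n(\psi)=\psi'(a)/\alpha_n,\qquad m_k^n(\psi)=\int\psi\bar f_n\chi_k\,d\mu_n .
\]
By Cauchy's theorem, $m_k^n(\psi)$ is a linear combination of $\psi'(a)$ and the two integrals $\oint_{\Gamma_j}\psi u_n^2\,dz$, with bounded coefficients. In this form it is defined on $H^\infty(\Omega)$, and bounded by $C\max_L|\psi|$. Along a subsequence, $\ell^n\to\ell$ and $m_k^n\to m_k$ uniformly on the unit ball of $H^\infty(\Omega)$. This defines $m$.

\smallskip
\noindent{\it Proof of (a).} For large $n$ we have $\psi\in\cA$ and $|\psi|<1$ on $\overline{D_n}$. Put $\phi=\psi\bar f_n$ and $\delta_n=1-\ell^n(\psi)$. Then $|\phi|\le1$, and $\int\phi\,d\mu=1-\delta_n\ge0$ by \eqref{res}. Hence $\delta_n\in[0,1]$ and
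\[
\|\psi-f_n\|_{L^2(\mu)}^2=\|\phi-1\|_{L^2(\mu)}^2\le2\delta_n .
\]
By \eqref{interior}, and since $m^n(f_n)=0$, we get $\max_L|\psi-f_n|+|m^n(\psi)|\le C\sqrt{\delta_n}$. Next,
\[
\Im m_k^n(\psi)=\int h_k\Im\phi\,d\mu+2\int\Re q_k\Im\phi\,d\mu .
\]
By Bessel's inequality, the first terms form a vector of length at most $\sqrt{2\delta_n}$. By \eqref{res} we have $\int(\phi-1)q_k\,d\mu=0$, and the imaginary part of this identity reads
\[
\int\Re q_k\Im\phi\,d\mu=\int(1-\Re\phi)\Im q_k\,d\mu .
\]
As $1-\Re\phi\ge0$, the right side has modulus at most $C\delta_n$. Now let $n\to\infty$.

\smallskip
\noindent{\it Proof of (b).} Choose $n$ so large that $\ell^n$ and $m_k^n$ are within $\e^3$ of their limits. Set
\[
F_0=f_n\,I+i\e\big(f_nh_1\,\sigma_1+f_nh_2\,\sigma_2\big)-\tfrac12\e^2(W_1+W_2)\,I .
\]
Its entries are in $\cA$. On $\p D_n$, put $|h|^2=h_1^2+h_2^2$ and $w=\bar f_n(W_1+W_2)$, so that $\Re w=|h|^2$. The matrix $\bar f_nF_0$ is normal, with eigenvalues $1-\frac12\e^2w\pm i\e|h|$. Their squared moduli are
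\[
1+\e^2\big(|h|^2-\Re w\big)+O(\e^3)=1+O(\e^3).
\]
So $\|F_0\|\le1+C\e^3$ on $D_n$. By \eqref{res},
\[
\Re\tau(\ell^n(F_0))=1-\tfrac12\e^2\int|h|^2d\mu=1-\e^2 .
\]
Also $\int h_lq_k\,d\mu=\int(f_nh_l)q_k\bar f_n\,d\mu=0$ by \eqref{res}. Hence $\int h_l\chi_k\,d\mu=\delta_{kl}$, and $m_k^n(F_0)=i\e\sigma_k+O(\e^2)$. The function $F=F_0/(1+2C\e^3)$ has the required properties. This completes the proof of Lemma \ref{lem:key}, and hence of Theorem \ref{holes}. \qed

\section{Thin Clusters}

In this section we prove Theorem \ref{thin}. We use Vitushkin's localization operator \cite[Chapter VIII]{Ga}. Let $\varphi$ be a smooth function supported in a disk of radius $t$, with $|\varphi|\le1$ and $|\nabla\varphi|\le C/t$. For bounded $\psi$, set
\[
V_\varphi\psi=\varphi\psi-\frac1{\pi z}*(\psi\,\bar\p\varphi).
\]
Then $\bar\p V_\varphi\psi=\varphi\,\bar\p\psi$, $V_\varphi\psi(\infty)=0$, and $\|V_\varphi\psi\|_\infty\le C\|\psi\|_\infty$. All constants in this section are absolute.

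Fix $d$, a small $\e\le d^{-1/2}$, and $\eta=\e^2/d$. Take a cluster as in \eqref{cluster}, and let $U=B(x_0,2r)\setminus X$. Let $\cG$ be the space of continuous functions on the sphere which vanish at $\infty$ and are holomorphic off a compact subset of $U$.

\smallskip
(a) \emph{Points where $\cG$ is small.} For $g\in\cG$ and $z\in X$, the function $\zeta\mapsto(g(\zeta)-g(z))/(\zeta-z)$ is in $\cG$, and its derivative at $\infty$ is $-g(z)$. Since $\gamma(U)\le\eta s$, this shows that
\begin{equation}\label{far}
|g(z)|\le2\eta\|g\|_\infty\quad\text{if }g\text{ is holomorphic in }B(z,s).
\end{equation}
By the Hahn--Banach theorem, the functional $g\mapsto g'(\infty)$ on $\cG$ is represented by a measure $\omega$ of total variation at most $\eta s$. So the same quotient gives
\[
|g(z)|\le2\|g\|_\infty\int\frac{d|\omega|(\zeta)}{|\zeta-z|},\qquad z\in X .
\]
The last integral has mean at most $2\eta$ over each disk $B(x_j,s)$. By the Ahlfors--Beurling inequality, $U$ has area at most $\pi\eta^2s^2$. Hence there are points $y_j\in X\cap B(x_j,s)$ with $|g(y_j)|\le8\eta\|g\|_\infty$ for all $g\in\cG$. We take $a=y_0$ as the base point defining $\cB$.

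Using a cutoff, regard each $\psi\in\cB$ as a smooth function on $\C$, bounded by $1$ and holomorphic near $X$. Let $\varphi_0$ equal $1$ on $B(x_0,r)$, with support in $B(x_0,2r)$. Then $V_{\varphi_0}\psi\in\cG$, and $\psi-V_{\varphi_0}\psi$ is bounded and holomorphic in $B(x_0,r)$. Comparing with the value at $a$, we find that
\begin{equation}\label{near}
\psi(z)=V_{\varphi_0}\psi(z)+O(\eta),\qquad z\in B(x_0,2\eta r).
\end{equation}
So the function $\beta(z)=\sup_{\psi\in\cB}|\psi(z)|$, defined on $X$, satisfies $\beta(y_j)\le C\eta<\e$.

\smallskip
(b) \emph{Points at distance $\e$ from $a$.} Let $1\le j\le d$. Since $x_j\notin X^\circ$, there is $w\in B(x_j,s)\setminus X$. Let $y$ be a point of the compact set $\{\beta\le\e\}$ nearest to $w$. Then $|y-w|\le|y_j-w|<2s$, so $y\in B(x_j,3s)$ and $y\ne a$. As $\beta(y)<1$, $y$ is not a peak point for $R(X)$.

Browder's theorem \cite{Br} states that, at a non-peak point $y$, the set of $z\in X$ with $|\psi(z)-\psi(y)|\le\e\|\psi\|_X$ for all $\psi\in R(X)$ has area density $1$. This set therefore meets the disk $B(w,|y-w|)$ arbitrarily near $y$. We obtain $z_j\in X\cap B(x_j,3s)$ with
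\[
\e<\beta(z_j)\le2\e .
\]

\smallskip
(c) \emph{Functions with almost disjoint supports.} Choose $\psi^{(j)}\in\cB$ with $\psi^{(j)}(z_j)>\e$. Let $\varphi_j$ equal $1$ on $B(x_j,4s)$, with support in $B(x_j,5s)$, and set $g_j=V_{\varphi_j}\psi^{(j)}\in\cG$. By \eqref{far}, $g_j=O(\eta)$ on $X\setminus B(x_j,6s)$. By \eqref{near}, and by \eqref{far} applied to $V_{\varphi_0}\psi^{(j)}-g_j$, we have $g_j(z_j)=\psi^{(j)}(z_j)+O(\eta)$. The disks $B(x_j,6s)$ are disjoint. Hence, for $\e$ small,
\[
\sum_{j=1}^d|g_j-g_j(a)|\le C_0\ \text{ on }X,\qquad\Re\big(g_j(z_j)-g_j(a)\big)\ge\e/2 .
\]

\smallskip
(d) \emph{Conclusion.} Let $\sigma_1,\dots,\sigma_d$ be anticommuting Hermitian unitary matrices, of size $N$. Then $\tau(\sigma_j\sigma_k)=\delta_{jk}$, and $\|\sum t_j\sigma_j\|\le2|t|$ for $t\in\C^d$. Suppose that $K=K_N(X)$ is finite, and set
\[
F=\frac1{2C_0K}\sum_{j=1}^d\big(g_j-g_j(a)\big)\sigma_j .
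\]
By Lemma \ref{lem:real}, $F$ agrees with a transfer function at $z_1,\dots,z_d$. There $\|Z\|\le2\e$, so $\|\cR\|\le8\e^2$ in \eqref{expand}. Thus
\[
\frac{d\e}{4C_0K}\le\Big|\sum_j\tau(\sigma_jF(z_j))\Big|\le\frac1N\sum_i|b_i||c_i|\,\Big\|\sum_j\psi_i(z_j)\sigma_j\Big\|+8d\e^2\le12\,\e\sqrt d .
\]
So $K_N(X)\ge\sqrt d/(48C_0)$, and $\sup_NK_N(X)=\infty$.

Finally, choose matrices $T_k$ with spectral set $X$, and functions $F_k$ with $\|F_k\|_X\le1$, such that $\|F_k(T_k)\|\to\infty$. Then $X$ is a spectral set for $T=\bigoplus T_k$. If $T$ were similar to an operator with a normal boundary dilation, the norms $\|F_k(T)\|$ would be bounded. \qed

\section{Existence of Dilations}\label{sec:suff}

We now assume (i) and (ii), and complete the proof of Theorem \ref{main}.

\begin{lem}[Peak points]\label{lem:peak}
Every $z\in\p X$ is a peak point for $R(X)$.
\end{lem}

\begin{proof}
Suppose that $z$ is not. By Curtis's criterion \cite[\S VIII.4]{Ga}, $\gamma(B(z,r)\setminus X)=o(r)$ as $r\to0$. By (ii), for small $r$, every component of $\C\setminus X^\circ$ which meets $\overline{B(z,r)}$ has diameter at most $r/2$. Hence $\{z\}$ is a component, and no component close to $z$ separates $z$ from $\infty$.

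By the first fact, there are disjoint nested Jordan curves in $X^\circ$ which surround $z$ and shrink to it. If a closed subset of the sphere separates two points, then so does one of its components. So, by the second fact, all but finitely many of these curves lie in one component $\Omega$ of $X^\circ$. Points outside $X$ accumulate at $z$, and so they occur in infinitely many of the regions between consecutive curves. Then $\Omega$ is infinitely connected, contrary to (i).
\end{proof}

\begin{lem}[Bounded approximation]\label{lem:approx}
Let $\Omega$ be a component of $X^\circ$, and let $g\in H^\infty(\Omega)$, extended by $0$. Then $g$ is the pointwise limit on $X^\circ$ of a bounded sequence in $R(X)$.
\end{lem}

\begin{proof}
An isolated point of $\p\Omega$ would be interior to $X$. So, by (i), $\p\Omega$ consists of one or two non-degenerate continua. By (ii), $\gamma(B(x,s)\setminus X)\ge cs$ for all $x\in\p\Omega$ and all small $s$.

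We follow Vitushkin's scheme. Take a partition of unity $\{\varphi_k\}$ subordinate to a grid of disks of radius $s$, so that $g=\sum V_{\varphi_k}g$ almost everywhere. A term is zero unless its disk contains a point $x_k\in\p\Omega$. In that case choose $h_k$ holomorphic off a compact subset of $B(x_k,s)\setminus X$, with $|h_k|\le1$, $h_k(\infty)=0$ and $|h_k'(\infty)|\ge cs/2$. A combination $g_k$ of $h_k$ and $h_k^2$ with bounded coefficients matches the first two Laurent coefficients of $V_{\varphi_k}g$ at $\infty$. Hence $|V_{\varphi_k}g-g_k|\le C\min(1,s^3|z-x_k|^{-3})$. Summing, we see that $\sum g_k\in\cO(X)$ differs from $g$ by at most $C\min(1,s/\dist(z,\p\Omega))$. Let $s\to0$.
\end{proof}

Let $A=R(X)$. Its bidual $A^{**}=A^{\perp\perp}$ is a weak-$*$ closed subalgebra of the commutative von Neumann algebra $\cW=C(X)^{**}$, which acts on the measures on $X$. Let $e\in\cW$ be the smallest projection with $e\omega=\omega$ for all measures $\omega\perp A$. Then $(1-e)\cW\subset A^{**}$, so that
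\[
A^{**}=eA^{**}\oplus(1-e)\cW .
\]
For $g\in A^{**}$ and $z\in X$, write $g(z)$ for the value of $g$ on the point mass at $z$. This is multiplicative and weak-$*$ continuous in $g$. For $z\in X^\circ$ we have $e(z)=1$, because the point mass at $z$ minus a circle average annihilates $A$.

\begin{lem}[Uniqueness]\label{lem:unique}
An element $g\in eA^{**}$ which vanishes on $X^\circ$ is zero.
\end{lem}

\begin{proof}
Let $\omega\perp A$, and let $\widehat\omega(z)=\int(\zeta-z)^{-1}d\omega(\zeta)$. Consider a point $z\in X$ where this integral converges absolutely; almost every point is of this kind. For rational $\psi$, the quotient $(\psi(\zeta)-\psi(z))/(\zeta-z)$ is in $A$, so $\widehat{\psi\omega}(z)=\psi(z)\widehat\omega(z)$. By weak-$*$ continuity, this holds for all $\psi\in A^{**}$. Taking powers of a peak function, we see that $\widehat\omega(z)=0$ if $z$ is a peak point.

By Lemma \ref{lem:peak}, it follows that $\widehat{g\omega}=0$ almost everywhere on $X$. It also vanishes off $X$, since $g\omega\perp A$. So $g\omega=0$ for every $\omega\perp A$, which means that $g=eg=0$.
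\end{proof}

Let $\Omega_j$ be the components of $X^\circ$. By Lemmas \ref{lem:approx} and \ref{lem:unique}, each $g\in H^\infty(\Omega_j)$, extended by $0$, is the restriction to $X^\circ$ of a unique element $\iota_j(g)\in eA^{**}$. Again by uniqueness, $\iota_j$ is a homomorphism, the $e_j=\iota_j(1)$ are orthogonal projections with sum $e$, and $e_j\psi=\iota_j(\psi|_{\Omega_j})$ for $\psi\in A$. The map $\iota_j$ is contractive, because the norm in $\cW$ is the spectral radius. By uniqueness and weak-$*$ compactness, it sends bounded pointwise convergent sequences to weak-$*$ convergent ones.

Let $X$ be a spectral set for $T$. The functional calculus of $T$ extends to a weak-$*$ continuous contractive homomorphism $\pi$ on $A^{**}$. The operators $\pi(1-e)$ and $\pi(e_j)$ are contractive idempotents, hence orthogonal projections. They commute with $T$ and add up to the identity. By Arveson's theorem, it suffices to prove $\|F(T)\|\le\|F\|_X$ on each of their ranges, for all matrix functions $F$.

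On the range of $\pi(1-e)$, the map $\pi$ is a contractive unital homomorphism of the commutative $C^*$-algebra $(1-e)\cW$. So it is completely contractive.

On the range of $\pi(e_j)$, let $\kappa$ be a conformal map of $\Omega_j$ onto a disk or an annulus, and let $Y$ be the closure of its image. Then $Y$ is a spectral set for $T_j=\pi(\iota_j(\kappa))$. By the theorems of Sz.-Nagy and Agler \cite{A85}, $\|G(T_j)\|\le\|G\|_Y$ for all rational matrix functions $G$ with poles off $Y$. Take for $G_k$ the Ces\`aro means of the Laurent series of $F\circ\kappa^{-1}$. Then $\|G_k\|_Y\le\|F\|_X$, and $G_k\circ\kappa\to F$ pointwise on $\Omega_j$. So $G_k(T_j)$ converges weak-$*$ to the restriction of $F(T)$, which therefore has norm at most $\|F\|_X$. The proof of Theorem \ref{main} is complete. \qed

\end{document}
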